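\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dv}{\operatorname{div}}

\title{The soap film on the cubical frame is area-minimizing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The familiar soap film spanning the edges of a cube has a small flat central face with four curved sides. We prove that it has least area among all surfaces separating the six faces of the cube, and that its three positions are the only minimizers. The proof constructs one paired calibration for the three films out of a foliation by capillary minimal surfaces. No numerical computation is used.
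\end{abstract}
\maketitle

\section*{Introduction}

The classical \emph{Plateau problem for the cubical frame} asks for the surface of least area which spans the twelve edges of a cube and separates its six faces from one another. The candidate has been known since Plateau's experiments \cite{Pl}; see also \cite{CR,AT}. It has thirteen sheets: a small flat central face parallel to two faces of the cube, four flat fins, and eight curved sheets.

For the regular tetrahedron the solution is the cone over the edges, as Lawlor and Morgan showed with their method of paired calibrations \cite{LM1}. Brakke \cite{B1} proved by a similar method that the corresponding cone for the hypercube in $\R^n$ is minimizing when $n\ge4$. In $\R^3$ the cone over the edges of the cube is not minimizing \cite{T}, and it remains non-minimizing if a wire is added along a diagonal \cite{DG}. Huff \cite{H} constructed curved films spanning prisms over regular polygons by complex-analytic methods. The minimality of sufficiently small pieces of curved triple junctions is proved in \cite{LM2}, and calibrations for soap films are studied theoretically and numerically in \cite{B2,B3}. To our knowledge, the minimality of the film on the cube has remained unproved.

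The purpose of this paper is to prove it. We show that the film with a central face minimizes area among all separating surfaces, with no assumption on their symmetry or topology (Theorem \ref{thm:main}). We also show that there are exactly three minimizers, one for each direction of the central face (Theorem \ref{thm:unique}).

Two features make the problem delicate. The film is not given by elementary formulas, and numerical experiments indicate that it improves on the cone by less than one part in a thousand. Moreover it is less symmetric than its boundary, so a calibration has to calibrate three different films at once, and these films cross each other.

In \S\ref{sec:partitions} we state the problem for partitions and prove the calibration principle that we need. Its six vector fields are allowed to have a nonzero divergence, provided that it is the same for all of them.

In \S\ref{sec:family} we give the central face a weight $2\gamma\in[1,\sqrt2]$ and solve the resulting problem among symmetric films. Weights for the interfaces between opposite chambers were already considered in \cite{B1}. As $\gamma$ increases the central face shrinks, and the solutions sweep out the region between the film and the cone.

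In \S\ref{sec:calibration} we use the unit normal of this foliation, once for each coordinate axis. The three resulting fields satisfy the required pointwise inequalities, but their divergences are concentrated on three different coordinate planes. We show that these divergences are the three projections of a single positive measure. Moving each of them along the corresponding axis makes them equal and preserves the inequalities.

In \S\ref{sec:unique} we discuss the case of equality and mention some open problems.

\section{Partitions spanning the cubical frame}\label{sec:partitions}

In this section we describe the competitors and reduce the lower bound for their area to the construction of six vector fields.

Points of $\R^3$ are written $X=(x,y,z)$. Throughout the paper
$$
s:=1/\sqrt2,\qquad C:=[-1,1]^3,\qquad U:=\{\pm e_1,\pm e_2,\pm e_3\}.
$$
The \emph{frame} is the union of the edges of $C$. For $u\in U$, we denote by $\Pi_u$ the infinite cone with vertex $0$ over the face of $C$ with outer normal $u$. We refer to \cite{AFP} for sets of finite perimeter.

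\begin{definition}
A \emph{spanning partition} is a partition $E=(E_u)_{u\in U}$ of $\R^3$ into sets of locally finite perimeter such that $E_u\setminus C=\Pi_u\setminus C$ for every $u$. All of this is understood up to Lebesgue null sets. We write $n_u$ for the \emph{inner} unit normal of $E_u$ and put $\Sigma_{uu'}:=\partial^*E_u\cap\partial^*E_{u'}$. The \emph{area} of $E$ is
$$
\A(E):=\sum_{\{u,u'\}}\Ha^2(\Sigma_{uu'}\cap C),
$$
where the sum is over unordered pairs of distinct labels.
\end{definition}

Recall that $\Ha^2$-almost every point of $\partial^*E_u$ lies in exactly one $\Sigma_{uu'}$, and that $n_{u'}=-n_u$ there \cite[\S4.4]{AFP}. The conical partition $(\Pi_u)$ has area $12\sqrt2$.

\begin{definition}\label{def:cal}
Let $\mu$ be a finite positive measure with compact support in the interior of $C$. A \emph{calibration with source $\mu$} is a family $(v_u)_{u\in U}$ of bounded Borel vector fields on $\R^3$ such that
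\begin{itemize}
\item[(i)] $|v_u-v_{u'}|\le1$ almost everywhere, for all $u,u'$;
\item[(ii)] $v_u=su$ almost everywhere in $\Pi_u\setminus C$;
\item[(iii)] $\dv v_u=\mu+\sigma_u$, where $\sigma_u$ is a Radon measure with $|\sigma_u|(C)=0$.
\end{itemize}
\end{definition}

The following is a form of the principle of paired calibrations \cite{LM1,B1}.

\begin{proposition}\label{prop:principle}
If $(v_u)$ is a calibration with source $\mu$, then every spanning partition satisfies
$$
\A(E)\ge12\sqrt2-\mu(\R^3).
$$
Suppose that equality holds, and let $\Omega\subset\R^3$ have full Lebesgue measure. Then for $\Ha^2$-almost every $X\in\Sigma_{uu'}\cap C$ there are points $X_k\in\Omega$ such that
\begin{equation}\label{eq:cluster}
X_k\to X,\qquad (v_u-v_{u'})(X_k)\to n_u(X).
\end{equation}
\end{proposition}

\begin{proof}
Fix $r>1$, and let the superscript $\varepsilon$ denote convolution with a nonnegative mollifier. Apply the Gauss--Green formula to $v_u^\varepsilon$ on $E_u\cap rC$ and sum over $u$. For small $\varepsilon$ we obtain
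\begin{multline*}
\sum_{\{u,u'\}}\int_{\Sigma_{uu'}\cap rC}(v_u^\varepsilon-v_{u'}^\varepsilon)\cdot n_u\,d\Ha^2\\
=\sum_u\int_{\Pi_u\cap\partial(rC)}v_u^\varepsilon\cdot u\,d\Ha^2-\mu(\R^3)-\sum_u\int_{E_u\cap rC}\sigma_u^\varepsilon\,dX .
\end{multline*}
As $\varepsilon\to0$, the first sum on the right tends to $12\sqrt2\,r^2$, and the upper limit of the modulus of the last sum is at most $\sum_u|\sigma_u|(rC)$. The part of the left side coming from $rC\setminus C$ has modulus at most $12\sqrt2(r^2-1)$. Letting $r\downarrow1$, we conclude that
$$
\lim_{\varepsilon\to0}\sum_{\{u,u'\}}\int_{\Sigma_{uu'}\cap C}(v_u^\varepsilon-v_{u'}^\varepsilon)\cdot n_u\,d\Ha^2=12\sqrt2-\mu(\R^3).
$$
The integrands are at most $1$, which proves the inequality. In the case of equality they tend to $1$ almost everywhere along a subsequence. Since $(v_u^\varepsilon-v_{u'}^\varepsilon)(X)$ is an average of nearby values of $v_u-v_{u'}$, which lie in the unit ball, \eqref{eq:cluster} follows.
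\end{proof}

\begin{remark}
The constant fields $v_u=su$ satisfy all the conditions with $\mu=0$, except that $|v_u-v_{-u}|=\sqrt2$. Thus the cone would be minimizing if interfaces between opposite chambers had weight $\sqrt2$. This explains the range of weights in the next section.
\end{remark}

\section{A family of capillary surfaces}\label{sec:family}

In this section we construct the film, together with a family of surfaces joining it to the cone. By symmetry it is enough to work in one quarter of $\Pi_{e_1}$. Put
$$
P:=\{0\le y\le x,\ 0\le z\le x\}\subset\R^3,\qquad
\Delta:=\{0\le y\le x\le1\}\subset\R^2,
$$
and denote their interiors by $P^\circ$ and $\Delta^\circ$.

\begin{definition}
Let $\G$ be the class of Lipschitz functions $g:\Delta\to[0,\infty)$ such that $g(1,y)=1$ and
$$
g(x-h,y)\le\big(g(x,y)-h\big)_+\qquad\text{for }0\le h\le x-y .
$$
For $\gamma\in[\frac12,s]$ and $g\in\G$, set
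$$
J_\gamma(g):=\int_{\{g>0\}}\sqrt{1+|\nabla g|^2}\,dx\,dy+\gamma\,|\{g=0\}|+\frac12\int_{\Delta\cap\{x=y\}}g\,d\Ha^1 .
$$
\end{definition}

The inequality in the definition says that $\partial_xg\ge1$ where $g>0$. It implies $g\le x$, so the graph of $g$ lies in $P$. The class $\G$ is closed under taking the maximum or the minimum of two functions.

We write unit vectors in the form $N=(-a,-b,c)$. For $\gamma\in[\frac12,s)$ we define
$$
K_\gamma:=\{N\in\mathbb S^2:\ b\ge0,\ a-b\ge s,\ c\ge\gamma\}.
$$
This is a triangle bounded by circular arcs, and $N_\infty:=(-s,0,s)$ is one of its vertices. On $K_\gamma$ we have
\begin{equation}\label{eq:K}
c\le s\le a,\qquad b/a\le1/4 .
\end{equation}
The second inequality follows from $a^2\ge\frac12$ and $2ab=1-c^2-(a-b)^2\le\frac14$.

We construct our surfaces from their Gauss images. This classical method was applied to soap films on prisms in \cite{H}. We give the full argument because we need every $\gamma\in[\frac12,s)$.

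\begin{proposition}\label{prop:existence}
For every $\gamma\in[\frac12,s)$ there is $f_\gamma\in\G$ with the following properties.
\begin{itemize}
\item[(i)] Its zero set is $Q_\gamma=\{0\le y\le\ell,\ y\le x\le\chi(y)\}$. Here $\ell>0$, and $\chi:[0,\ell]\to[\ell,1)$ is nonincreasing and $\frac14$-Lipschitz, with $\chi(\ell)=\ell$.
\item[(ii)] The closure $S_\gamma$ of its graph over $\Delta\setminus Q_\gamma$ is a topological disc whose interior is a minimal surface. The upward unit normal extends to a homeomorphism of $S_\gamma$ onto $K_\gamma$. It equals $N_\infty$ at $(1,1,1)$ and satisfies
$$
c=\gamma\ \text{ on }\{z=0\},\qquad b=0\ \text{ on }\{y=0\},\qquad a-b=s\ \text{ on }\{x=y\}.
$$
\item[(iii)] The map $X\mapsto(y/x,z/x)$ is a homeomorphism of $S_\gamma$ onto $[0,1]^2$, and a diffeomorphism between the interiors.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the parametrization.} Let $N_0$ be the vertex of $K_\gamma$ where $c=\gamma$ and $a-b=s$, and let $N_1$ be the vertex where $c=\gamma$ and $b=0$. The angles at $N_0,N_1,N_\infty$ are $\pi\alpha_0$, $\pi/2$, $\pi\alpha$, where $0<\alpha_0<1$ and $\cos\pi\alpha=\sqrt{2/3}$. In particular $0<\alpha<\frac12$.

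Orient the sphere so that there is a conformal map $N$ of the upper half-plane onto the interior of $K_\gamma$ sending $0,1,\infty$ to $N_0,N_1,N_\infty$. Write $w=\xi+i\eta$ and $\lambda:=|N_\xi|=|N_\eta|$. By Schwarz reflection, $\lambda$ is smooth and positive on the closed half-plane minus $\{0,1\}$. Near each vertex we can straighten the two sides by a M\"obius map, take a power, and reflect. This gives
\begin{equation}\label{eq:lambda}
\lambda\asymp|w|^{\alpha_0-1},\qquad\lambda\asymp|w-1|^{-1/2},\qquad\lambda\asymp|w|^{-1-\alpha}
\end{equation}
near $0$, $1$, $\infty$ respectively.

Differentiating $N_{\bar w}\cdot N=N_{\bar w}\cdot N_{\bar w}=0$ and $N_w\cdot N_{\bar w}=\lambda^2/2$, we see that $\lambda^{-2}N_{\bar w}$ is holomorphic. Given $d>1$, we use the principal square root to define
$$
q(w):=\frac1{w(w-1)\sqrt{1-w/d}},\qquad X(w):=2\operatorname{Re}\int^wq\,\lambda^{-2}N_{\bar w}\,dw .
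$$
Then $X$ is a conformal harmonic immersion with unit normal $N$, and
\begin{equation}\label{eq:Xxi}
X_\xi=\lambda^{-2}\big(\operatorname{Re}q\;N_\xi-\operatorname{Im}q\;N_\eta\big),\qquad|X_\xi|=|X_\eta|=|q|/\lambda .
\end{equation}
Near $0,1,d,\infty$ the function $|q|/\lambda$ is comparable to $|w|^{-\alpha_0}$, $|w-1|^{-1/2}$, $|w-d|^{-1/2}$, $|w|^{\alpha-3/2}$ respectively. Hence $X$ extends continuously to the closed half-plane, including $\infty$.

\emph{Step 2: the boundary.} On the real axis $N_\xi$ is tangent to $\partial K_\gamma$, and on $(1,\infty)$ we have $N_\eta=-\lambda e_2$. So \eqref{eq:Xxi} gives the following table.
$$
\begin{array}{c|c|c|c}
\text{interval}&\text{side of }K_\gamma&q/|q|&X_\xi\text{ is a positive multiple of}\\ \hline
(-\infty,0)&a-b=s&1&-(c,c,a+b)\\
(0,1)&c=\gamma&-1&(b,-a,0)\\
(1,d)&b=0&1&(c,0,a)\\
(d,\infty)&b=0&i&(0,1,0)
\end{array}
$$
We choose the constant of integration so that the first three arcs lie in the planes $\{x=y\}$, $\{z=0\}$, $\{y=0\}$. Then
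$$
X(0)=(\ell,\ell,0),\quad X(1)=(m,0,0),\quad X(d)=(L,0,H),\quad X(\infty)=(L,L,H),
$$
with $0<\ell<m<L$ and $H>0$. Integrating $d(z-x)$ along the third arc and $d(x-y)$ along the second, we find
$$
H-L=\int_1^d(a-c)\frac{|q|}\lambda\,d\xi-\int_0^1\frac{a+b}{\sqrt{1-\gamma^2}}\,\frac{|q|}\lambda\,d\xi .
$$
Both integrals depend continuously on $d$. Note that $N$ and $\lambda$ do not depend on $d$.

As $d\downarrow1$, the first integral is bounded by a constant times
$$
\int_1^d(\xi-1)^{-1/2}(d-\xi)^{-1/2}\,d\xi=\pi .
$$
The second tends to $+\infty$ by monotone convergence, since its limiting integrand is comparable to $(1-\xi)^{-1}$ near $1$.

As $d\to\infty$, the second integral decreases. For $\xi\ge2$ we have $a-c\asymp|N-N_\infty|\asymp\xi^{-\alpha}$. Therefore the first integrand is at least $c_0/\xi$ on $(2,d)$, with $c_0>0$ independent of $d$, and the first integral tends to $+\infty$.

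We can thus fix $d$ so that $H=L$. After a dilation, $H=L=1$.

\emph{Step 3: the two projections.} We use the following fact. If a continuous map of a closed disc into the plane is a local diffeomorphism in the interior and is injective on the boundary, then it is a homeomorphism onto a closed Jordan domain. Indeed, all interior preimages count with the same sign. By degree theory, a point inside the boundary curve has one preimage and a point outside has none. By openness, no interior point is mapped onto the curve.

The table and the inequality $c>0$ show that this applies to the projection of $X$ on the $xy$-plane. Hence the surface is the graph of a function $f_\gamma$ over the part of $\Delta$ to the right of the second arc. This arc has the form $x=\chi(y)$ with $\chi'=-b/a$. We extend $f_\gamma$ by zero to $\Delta$. In the interior of the surface, $\nabla f_\gamma=(a,b)/c$, so $|\nabla f_\gamma|\le\sqrt3$ and $\partial_xf_\gamma>1$. Together with \eqref{eq:K}, this proves $f_\gamma\in\G$, (i) and (ii). It also shows that $f_\gamma<x$ in $\Delta^\circ$.

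Consequently $X\cdot N=cz-ax-by<0$ in the interior of $S_\gamma$, so the map in (iii) is a local diffeomorphism there. By the table, it sends the four arcs monotonically onto the four sides of the square. On the first and third arcs this uses $dz/dx>1\ge z/x$. The same fact now proves (iii).
\end{proof}

By (iii), the dilates of $S_\gamma$ foliate $P\setminus\{0\}$. Let $\rho_\gamma$ be the $1$-homogeneous function equal to $1$ on $S_\gamma$, and let $\nu_\gamma$ be the $0$-homogeneous extension of the upward normal. Both are continuous on $P\setminus\{0\}$ and smooth in $P^\circ$. Since the leaves are minimal, $\dv\nu_\gamma=0$ in $P^\circ$. By (ii), the outer normal component of $\nu_\gamma$ on $\partial P$ equals
\begin{equation}\label{eq:flux}
-\gamma\ \text{ on }\{z=0\},\qquad0\ \text{ on }\{y=0\},\qquad\tfrac12\ \text{ on }\{x=y\}.
\end{equation}
For $\gamma=s$ we put $f_s:=x$, $Q_s:=\{0\}$ and $\nu_s:=N_\infty$. Then \eqref{eq:flux} still holds.

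The Gauss--Green formula holds for $\nu_\gamma$ on every bounded subset of $P$ with finite perimeter. To see this, apply it to the smooth field $\nu_\gamma(\cdot+\varepsilon X_0)$, where $X_0\in P^\circ$, and let $\varepsilon\downarrow0$.

\begin{lemma}\label{lem:min}
Let $\gamma\in[\frac12,s]$ and $g\in\G$. Denote by $S(g)$ the graph of $g$ over $\{g>0\}$ and by $n_g$ its upward normal. Then
\begin{equation}\label{eq:excess}
J_\gamma(g)-J_\gamma(f_\gamma)=\int_{S(g)}(1-\nu_\gamma\cdot n_g)\,d\Ha^2 .
\end{equation}
Moreover, $f_\gamma$ is the only minimizer of $J_\gamma$ in $\G$.
\end{lemma}

\begin{proof}
Apply the Gauss--Green formula on $\{(x,y)\in\Delta,\ 0<z<g\}$. The flux through $\{x=1\}$ does not depend on $g$. By \eqref{eq:flux}, neither does
$$
\int_{S(g)}\nu_\gamma\cdot n_g\,d\Ha^2+\gamma\,|\{g=0\}|+\frac12\int_{\Delta\cap\{x=y\}}g\,d\Ha^1 .
$$
For $g=f_\gamma$ this quantity is $J_\gamma(f_\gamma)$, which proves \eqref{eq:excess}.

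If $g$ is a minimizer, then $n_g=\nu_\gamma$ almost everywhere on $S(g)$. For $\gamma=s$ this gives $g=x$. Let $\gamma<s$. The set $\{g=x\}$ is null, because $\nu_\gamma=N_\infty$ only on the ray through $(1,1,1)$. For fixed $y$, the set $I_y:=\{x\in(y,1):g(x,y)>0\}$ is an interval ending at $1$, on which $x-g$ is nonincreasing. Thus, for almost every $y$, the curve $x\mapsto(x,y,g(x,y))$, $x\in I_y$, lies in $P^\circ$ and is orthogonal to $\nu_\gamma$. Along it $\rho_\gamma$ is constant and equal to $\rho_\gamma(1,y,1)=1$. Hence $g=f_\gamma$ on $I_y$, and both functions vanish to the left of $I_y$.
\end{proof}

\begin{lemma}\label{lem:monotone}
The map $\gamma\mapsto f_\gamma$ is nondecreasing on $[\frac12,s]$ and continuous in the uniform norm. The surfaces $S_\gamma\cap P^\circ$, $\gamma<s$, are pairwise disjoint.
\end{lemma}

\begin{proof}
If $\gamma<\gamma'$, then
$$
J_\gamma(f_\gamma\wedge f_{\gamma'})+J_{\gamma'}(f_\gamma\vee f_{\gamma'})=J_\gamma(f_\gamma)+J_{\gamma'}(f_{\gamma'})-(\gamma'-\gamma)\,|Q_{\gamma'}\setminus Q_\gamma| .
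$$
Lemma \ref{lem:min} gives $f_\gamma\wedge f_{\gamma'}=f_\gamma$. Suppose that $\gamma'<s$ and that the two surfaces meet in $P^\circ$. The strong maximum principle then gives $S_\gamma\subset S_{\gamma'}$. Hence $K_\gamma\subset K_{\gamma'}$, which is false.

Let $\gamma_k\to\gamma$. The functions $f_{\gamma_k}$ are equi-Lipschitz, and every uniform limit $g$ of a subsequence belongs to $\G$. The first two terms of $J_\gamma(g)$ add up to
$$
\int_\Delta\big(\sqrt{1+|\nabla g|^2}-1\big)\,dx\,dy+(1-\gamma)|\{g>0\}|+\gamma|\Delta|,
$$
so $J_\gamma$ is lower semicontinuous. Since $J_{\gamma_k}\to J_\gamma$ uniformly on $\G$, the limit $g$ minimizes $J_\gamma$. Therefore $g=f_\gamma$.
\end{proof}

We can now define the film.

\begin{definition}\label{def:film}
Extend $f_{1/2}$ to $[-1,1]^2$ by the symmetries of the square, and by $\max\{|x|,|y|\}$ outside the square. Call the extension $F$, and put
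$$
E^*_{\pm e_3}:=\{\pm z>F(x,y)\},\qquad E^*_u:=\Pi_u\setminus(E^*_{e_3}\cup E^*_{-e_3})\quad\text{for }u\ne\pm e_3 .
$$
The \emph{standard film} $\Sigma^*$ is the closure of the union of the interfaces of $E^*$ in $C$.
\end{definition}

The eight curved sheets of $\Sigma^*$ consist of sixteen copies of $S_{1/2}$, and its central face consists of eight copies of $Q_{1/2}$. Its four fins lie in the planes $x=\pm y$. Adding their areas, we get
\begin{equation}\label{eq:area}
\A(E^*)=16\,J_{1/2}(f_{1/2})<16\,J_{1/2}(f_s)=12\sqrt2 .
\end{equation}

\section{The calibration}\label{sec:calibration}

In this section we turn the surfaces $S_\gamma$ into a calibration and prove that $E^*$ is a minimizer.

By Lemma \ref{lem:monotone}, every $X\in P^\circ$ lies on exactly one of the surfaces
\begin{equation}\label{eq:leaves}
S_\gamma\quad(\tfrac12\le\gamma<s),\qquad rS_{1/2}\quad(r>1).
\end{equation}
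We call them the \emph{leaves}. Put $\Gamma(X):=\gamma$ in the first case and $\Gamma(X):=\frac12$ in the second. The unit normal of the leaf through $X$ is
$$
\beta(X):=\nu_{\Gamma(X)}(X).
$$
For $\frac12<\gamma<s$, the sets $\{\Gamma>\gamma\}=\{\rho_\gamma<1\}$ and $\{\Gamma<\gamma\}=\{\rho_\gamma>1\}$ are open in $P^\circ$, so $\Gamma$ is continuous. By the interior estimates for the minimal surface equation \cite{GT}, the convergence in Lemma \ref{lem:monotone} is locally smooth on $\Delta^\circ\cap\{f_\gamma>0\}$. Hence $\nu_\gamma(X)$ is jointly continuous on $[\frac12,s)\times P^\circ$, and $\beta$ is continuous on $P^\circ$.

Let $\widehat Q_\gamma\subset\R^2$ be the union of the images of $Q_\gamma$ under the symmetries of the square, and set
$$
\omega:=\int_{1/2}^s\mathbf 1_{\widehat Q_\gamma}\,d\gamma .
$$
Clearly $0\le\omega\le s-\frac12$. If $X\in P^\circ$ and $(x,y)\in Q_\gamma$, then $\Gamma(X)\ge\gamma$. Moreover $\beta(X)=(-a,-b,c)$ lies in the interior of $K_{\Gamma(X)}$. Thus in $P^\circ$
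\begin{equation}\label{eq:beta}
b>0,\qquad a>s+b,\qquad s>c>\Gamma\ge\tfrac12+\omega(x,y).
\end{equation}

Let $G$ be the symmetry group of the cube, and let $G_3$ be the subgroup of order $16$ which preserves the $z$-axis. The images of $P$ under $G_3$ tile the four lateral cones $\Pi_u$. We define a vector field $W$ by
$$
W:=\beta+se_1-\tfrac12e_3\ \text{ in }P^\circ,\qquad W:=(s-\tfrac12)e_3\ \text{ in }\Pi_{e_3},
$$
and by requiring $W(RX)=RW(X)$ for $R\in G_3$.

\begin{lemma}\label{lem:div}
We have $\dv W=2\omega\,\Ha^2|_{\{z=0\}}+\sigma$, where $\sigma$ is a Radon measure with $|\sigma|(C)=0$. Moreover
\begin{equation}\label{eq:mass}
\int_{\R^2}2\omega\,dx\,dy=12\sqrt2-\A(E^*).
\end{equation}
\end{lemma}

\begin{proof}
Take a subdivision $\frac12=\gamma_0<\dots<\gamma_n=s$ with constant step $\delta$, and write $k$ in place of $\gamma_k$ in subscripts. The minimality of $f_{k-1}$ and $f_k$ gives
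\begin{equation}\label{eq:steps}
\delta|Q_k|\le J_k(f_k)-J_{k-1}(f_{k-1})\le\delta|Q_{k-1}| .
\end{equation}
Summing and letting $\delta\to0$, we get $\int_{1/2}^s|Q_\gamma|\,d\gamma=J_s(f_s)-J_{1/2}(f_{1/2})$. Multiplying by $16$ gives \eqref{eq:mass}.

Define $\beta_\delta:=\nu_k$ on $\{(x,y)\in\Delta,\ f_{k-1}<z\le f_k\}$ for $k=1,\dots,n$, and $\beta_\delta:=\nu_0$ on the rest of $P$. Then $\beta_\delta\to\beta$ pointwise in $P^\circ$. For $\varphi\in C_c^\infty(\R^3)$, the Gauss--Green formula on each piece gives
$$
\int_P\beta_\delta\cdot\nabla\varphi\,dX=\sum_{k=1}^n\int_{S_{k-1}}(1-\nu_k\cdot\nu_{k-1})\,\varphi\,d\Ha^2+\int_{\partial P}j_\delta\,\varphi\,d\Ha^2 .
$$
By \eqref{eq:flux}, the outer flux $j_\delta$ is $0$ on $\{y=0\}$ and $\frac12$ on $\{x=y\}$. On $\{z=x\}$ it is $1$ for $x<1$ and $\nu_0\cdot N_\infty$ for $x>1$. On $\{z=0\}$ it is $-\frac12-\delta\sum_k\mathbf 1_{Q_{k-1}}$, which converges uniformly to $-\frac12-\omega$. By \eqref{eq:excess} and \eqref{eq:steps},
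$$
\int_{S_{k-1}}(1-\nu_k\cdot\nu_{k-1})\,d\Ha^2=J_k(f_{k-1})-J_k(f_k)\le\delta\big(|Q_{k-1}|-|Q_k|\big).
$$
The interior terms therefore add up to $O(\delta)$. In the limit, $\beta$ is divergence-free in $P^\circ$ and its outer flux is $\lim j_\delta$.

It follows that the outer flux of $W|_P$ is $0$ on $\{y=0\}$ and on $\{x=y\}$, and is $-\omega$ on $\{z=0\}$. On $\{z=x<1\}$ it is $\frac12-\frac s2$, which equals $(s-\frac12)e_3\cdot N_\infty$. So the normal component of $W$ has no jump there. Adding the contributions of all the pieces proves the formula for $\dv W$. The measure $\sigma$ has bounded density on the part of $\partial\Pi_{e_3}\cup\partial\Pi_{-e_3}$ outside $C$.
\end{proof}

The divergence of $W$ singles out the plane $\{z=0\}$. The next lemma allows us to restore the full symmetry.

\begin{lemma}\label{lem:marginal}
There is a $G$-invariant positive measure $\mu$, with compact support in the interior of $C$, whose projection on the $xy$-plane is $2\omega\,dx\,dy$.
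\end{lemma}

\begin{proof}
Fix $\gamma<s$, and let $\ell,\chi$ be as in Proposition \ref{prop:existence}. The part of $\widehat Q_\gamma$ in the positive quadrant is the union of $[0,\ell]^2$, of
$$
D:=\{0\le y\le\ell,\ \ell\le x\le\chi(y)\},
$$
and of the reflection $D'$ of $D$ in the diagonal. On $[0,\ell]^2$ define $h(y,z):=|\chi'(y+z)|$ if $y+z<\ell$, and $h(y,z):=0$ otherwise. This function is symmetric, and $0\le h\le\frac14$.

Let $m_1$ be the image of $h\,dy\,dz$ under $(y,z)\mapsto(\chi(y+z),y,z)$. It is invariant under the exchange of $y$ and $z$. For fixed $y$, the map $z\mapsto\chi(y+z)$ carries $h(y,z)\,dz$ to Lebesgue measure on $[\ell,\chi(y)]$. Hence the projection of $m_1$ on the $xy$-plane has density $\mathbf 1_D$. Let $m_2,m_3$ be obtained from $m_1$ by exchanging $x$ with $y$ and with $z$, respectively. Then $m_1+m_2+m_3$ is invariant under permutations of the coordinates, and its projection on the $xy$-plane has density $\mathbf 1_D+\mathbf 1_{D'}+h$.

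Let $h_1(x)$ be the mean of $h(x,\cdot)$ on $[0,\ell]$, and let $h_0$ be the mean of $h$ on $[0,\ell]^2$. Define $m_0$ on $[0,\ell]^3$ by the symmetric density
$$
\frac1\ell\Big(1-h(x,y)-h(x,z)-h(y,z)+h_1(x)+h_1(y)+h_1(z)-h_0\Big).
$$
This density is nonnegative because $h\le\frac14$, and its integral in $z$ is $1-h(x,y)$.

Reflecting $m_0+m_1+m_2+m_3$ into the eight octants, we obtain a $G$-invariant positive measure $\mu_\gamma$ whose projection has density $2\cdot\mathbf 1_{\widehat Q_\gamma}$. Since $Q_\gamma\subset Q_{1/2}$, all these measures are supported in one compact subset of the interior of $C$. We take for $\mu$ a weak limit of Riemann sums $\delta\sum_{k=0}^{n-1}\mu_{\gamma_k}$.
\end{proof}

Disintegrate $\mu$ as $\mu_{x,y}(dz)\,dx\,dy$, where $\mu_{x,y}$ is an even measure on $(-1,1)$ of mass $2\omega(x,y)$. Put
$$
\theta(x,y,z):=\mu_{x,y}\big((|z|,\infty)\big).
$$
We choose the disintegration so that $\theta$ is $G_3$-invariant. Note that $0\le\theta\le\omega$, and that $\theta=0$ outside $C$. Define
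$$
V:=W-\operatorname{sgn}(z)\,\theta\,e_3 .
$$
Almost everywhere we have $\operatorname{sgn}(z)\,\theta=2\omega\mathbf 1_{\{z>0\}}-\mu_{x,y}((-\infty,z])$. Hence Lemma \ref{lem:div} gives
\begin{equation}\label{eq:divV}
\dv V=\mu+\sigma .
\end{equation}
For $u\in U$ choose $R\in G$ with $Re_3=\pm u$, and set
\begin{equation}\label{eq:fields}
v_u(X):=RV(R^{-1}X)+\tfrac12u .
\end{equation}
Since $V$ is $G_3$-equivariant, the choice of $R$ does not matter. By construction
\begin{equation}\label{eq:sym}
v_u-v_{-u}=u,\qquad v_{Ru}(RX)=Rv_u(X)\quad\text{for }R\in G .
\end{equation}

\begin{proposition}\label{prop:cal}
The fields \eqref{eq:fields} form a calibration with source $\mu$.
\end{proposition}

\begin{proof}
Condition (ii) of Definition \ref{def:cal} is immediate. Condition (iii) follows from \eqref{eq:divV} and the invariance of $\mu$. By \eqref{eq:sym}, it suffices to check (i) at a point $(x,y,z)\in P^\circ$. Write $\beta(x,y,z)=(-a,-b,c)$ and $\beta(x,z,y)=(-a',-b',c')$. Then
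\begin{equation}\label{eq:three}
\begin{aligned}
v_{e_1}&=se_1+(-t_1,0,0),\\
v_{e_2}&=se_1+(-a',\,c'-t_2,\,-b'),\\
v_{e_3}&=se_1+(-a,\,-b,\,c-t_3),
\end{aligned}
\end{equation}
where $t_1=\theta(z,y,x)$, $t_2=\theta(x,z,y)$ and $t_3=\theta(x,y,z)$ are nonnegative. By \eqref{eq:beta} and $\theta\le\omega\le s-\frac12$,
\begin{equation}\label{eq:margins}
a-t_1\ge\tfrac12+(a-s)>\tfrac12,\qquad c-t_3\ge\tfrac12+(c-\Gamma)>\tfrac12 .
\end{equation}
The same bounds hold for $a'-t_1$ and $c'-t_2$, with $\Gamma$ evaluated at $(x,z,y)$. It follows that
\begin{equation}\label{eq:half}
(v_{e_i}-v_{e_j})\cdot e_i>\tfrac12\qquad\text{for all }i\ne j .
\end{equation}

From \eqref{eq:three} and \eqref{eq:margins} we get $|v_{e_3}-v_{e_1}|^2\le a^2+b^2+c^2=1$, and likewise $|v_{e_2}-v_{e_1}|\le1$. Next, \eqref{eq:beta} gives
$$
aa'-bc'-cb'>(s+b)(s+b')-sb-sb'>\tfrac12 .
$$
Therefore
\begin{equation}\label{eq:strict}
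\begin{aligned}
|v_{e_3}-v_{e_2}|^2&\le(a-a')^2+(b+c')^2+(c+b')^2\\
&=2-2(aa'-bc'-cb')<1 .
\end{aligned}
\end{equation}
This settles the pairs of positive labels.

Replacing $v_{e_i}$ by $v_{-e_i}$ in $v_{e_i}-v_{e_j}$ subtracts $1$ from the $i$-th component. By \eqref{eq:half}, this decreases the modulus of that component. In the same way, replacing $v_{e_j}$ by $v_{-e_j}$ decreases the modulus of the $j$-th component. So $|v_u-v_{u'}|\le1$ whenever $u\perp u'$. Finally, $|v_u-v_{-u}|=1$.
\end{proof}

\begin{theorem}\label{thm:main}
Every spanning partition $E$ satisfies $\A(E)\ge\A(E^*)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:marginal} and \eqref{eq:mass}, we have $12\sqrt2-\mu(\R^3)=\A(E^*)$. Now apply Propositions \ref{prop:principle} and \ref{prop:cal}.
\end{proof}

The theorem can be restated for sets.

\begin{corollary}
\begin{itemize}
\item[(i)] Let $M\subset C$ be a compact set containing the frame, such that no component of $C\setminus M$ meets two different faces. Then $\Ha^2(M)\ge\Ha^2(\Sigma^*)$.
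\item[(ii)] If $\Phi:\Sigma^*\to\R^3$ is Lipschitz and fixes the frame pointwise, then $\Ha^2(\Phi(\Sigma^*))\ge\Ha^2(\Sigma^*)$. In particular, $\Sigma^*$ is minimizing in the sense of Almgren with respect to the frame.
\end{itemize}
\end{corollary}

\begin{proof}
(i) We may assume $\Ha^2(M)<\infty$. Give each component of $C\setminus M$ the label of the face it meets, or the label $e_1$ if it meets none. Give $\Pi_u\setminus C$ the label $u$. Within $C$, the boundaries of the six resulting sets lie in $M$. So these sets have locally finite perimeter \cite[Proposition 3.62]{AFP}, and they form a spanning partition of area at most $\Ha^2(M)$.

(ii) Composing with the nearest point projection on $C$, we may assume that $M:=\Phi(\Sigma^*)\subset C$. The boundary of the face with normal $u$ bounds the disc $\partial E_u^*\cap C\subset\Sigma^*$, so it is null-homotopic in $M$. Suppose that a path in $C\setminus M$ joins this face to another one. Closing it outside $C$ gives a loop which avoids $M$ and links the boundary of the face once. This is impossible, so (i) applies.
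\end{proof}

\section{Uniqueness of the minimizer and open problems}\label{sec:unique}

The calibration is invariant under $G$, so it calibrates all three positions of the standard film. We now show that it calibrates nothing else.

\begin{theorem}\label{thm:unique}
Up to null sets, the only spanning partitions of least area are $E^*$ and the two partitions obtained from it by permuting the coordinate axes.
\end{theorem}

\begin{proof}
Let $E$ be a minimizer. We use \eqref{eq:cluster} with $\Omega:=\bigcup_{R\in G}RP^\circ$. The complement of $\Omega$ lies in the nine planes of symmetry of the cube. Since $\beta$ and $\Gamma$ are continuous, the strict inequalities \eqref{eq:half} and \eqref{eq:strict} hold uniformly on compact subsets of $P^\circ$.

\emph{Step 1: the chambers are Lipschitz epigraphs.} In $\Omega$ we have $|v_u-v_{u'}-u|=|v_{-u}-v_{u'}|\le1$. Hence \eqref{eq:cluster} gives $|n_u-u|\le1$, that is,
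\begin{equation}\label{eq:cone}
n_u\cdot u\ge\tfrac12\qquad\Ha^2\text{-almost everywhere on }\partial^*E_u\cap C.
\end{equation}
Outside $C$ we have $n_u\cdot u=s$. Thus $\mathbf 1_{E_u}$ is nondecreasing in every direction within an angle $\pi/6$ of $u$, and $E_u$ is the epigraph, in the direction $u$, of a Lipschitz function. In particular
$$
E_{e_3}=\{z>g^+(x,y)\},\qquad E_{-e_3}=\{z<g^-(x,y)\},
$$
where $g^\pm=\pm\max\{|x|,|y|\}$ outside $(-1,1)^2$.

\emph{Step 2: $E_u\subset\{X\cdot u\ge0\}$.} By symmetry we take $u=-e_3$. Consider a point $X\in\Sigma_{uu'}$ with $z>0$ and $u'\perp e_3$, at which \eqref{eq:cluster} holds. By \eqref{eq:half} and \eqref{eq:sym}, the third component of $v_u-v_{u'}$ is larger than $-\frac12$ in $\Omega\cap\{z>0\}$, uniformly on compact subsets. Comparing with \eqref{eq:cone}, we find that $X\notin\Omega$ and $n_u\cdot e_3=-\frac12$. Such points form a null set, because the unit normals of the planes of symmetry have third component $0$, $\pm s$ or $\pm1$.

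So almost every point of $\partial^*E_u\cap\{z>0\}$ has $u'=e_3$, and there $n_u=-e_3$ by \eqref{eq:cluster}. Hence $\nabla g^-=0$ almost everywhere on $\{g^->0\}$. The positive part of $g^-$ is therefore constant, and thus zero.

\emph{Step 3: on $\Delta$, either $g^+\ge x$ or $g^+=f_\gamma$ for some $\gamma<s$.} By Step 2 and \eqref{eq:strict}, almost every point $X$ of $\partial^*E_{e_3}\cap P^\circ$ belongs to $\Sigma_{e_3e_1}$. By \eqref{eq:cluster} and \eqref{eq:three}, the normal there has the form $(-a+t,-b,c-t')$, where $\beta(X)=(-a,-b,c)$, $0\le t<a$ and $0\le t'<c$. Being a unit vector, it equals $\beta(X)$. Thus, over the open set
$$
O:=\{(x,y)\in\Delta^\circ:0<g^+(x,y)<x\},
$$
the graph of $g^+$ is almost everywhere tangent to the leaves \eqref{eq:leaves}.

If $O$ is empty, then $g^+\ge x$, since $g^+\ge0$, $\Delta^\circ$ is connected, and $g^+(1,y)=1$. Otherwise let $p\in O$, and let $\phi$ be the function whose graph is the leaf through $(p,g^+(p))$. The nearby leaves are graphs of uniformly Lipschitz solutions $\psi$ of the minimal surface equation over a fixed disc around $p$, and each difference $\psi-\phi$ has a sign. The Harnack inequality and the interior gradient estimate \cite{GT} give $|\nabla(\psi-\phi)|\le c_1|\psi-\phi|$ on a smaller disc, with $c_1$ independent of $\psi$. Consequently
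$$
|\nabla(g^+-\phi)|\le c_1|g^+-\phi|\qquad\text{almost everywhere near }p .
$$
By Gronwall's lemma, $g^+=\phi$ near $p$.

This argument applies at every point of $O$. So $g^+=\phi$ on the whole component of $\Delta^\circ\cap\{\phi>0\}$ containing $p$. This component reaches the side $\{x=1\}$, where $g^+=1$, and this excludes the leaves $rS_{1/2}$ with $r>1$. Hence $g^+=f_\gamma$ on $\Delta\setminus Q_\gamma$ for some $\gamma<s$. Since the leaves are disjoint, all points of $O$ lead to the same $\gamma$, and so $O$ does not meet $Q_\gamma$. The interior of $Q_\gamma$ is connected and $g^+$ vanishes on the arc $x=\chi(y)$. Therefore $g^+=0$ on $Q_\gamma$.

\emph{Step 4: conclusion.} Step 3 applies, by symmetry, to each of the six chambers and to each of the eight triangles of the corresponding square. For a given chamber the same alternative holds on all eight triangles, by continuity along their common sides near the origin. If the first alternative holds for every chamber, then $E_u\subset\Pi_u$ for all $u$. So $E$ is the conical partition, contrary to \eqref{eq:area}.

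We may therefore assume that the second alternative holds for $E_{e_3}$. Over $\{g^+=0\}$ we have $n_{e_3}=e_3$, so by \eqref{eq:cone} the chamber on the other side is $E_{-e_3}$. Thus the second alternative holds for $E_{-e_3}$ too, and exchanging their roles shows that $g^+$ and $g^-$ have the same zero set. These two chambers fill a neighbourhood of the origin. The other four must then satisfy the first alternative, so $E_u=\Pi_u\setminus(E_{e_3}\cup E_{-e_3})$ for $u\ne\pm e_3$. As in \eqref{eq:area}, the area $\A(E)$ is a sum of sixteen terms of the form $J_{1/2}(f_\gamma)$. By Lemma \ref{lem:min}, all sixteen functions equal $f_{1/2}$. Hence $E=E^*$.
\end{proof}

\begin{remark}
The argument uses the full symmetry of the cube, since the three fields obtained from $W$ must have divergences of equal mass. We do not know the minimizers for a general rectangular box. It would also be interesting to know whether a similar construction works for the frames of the regular octahedron and dodecahedron.
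\end{remark}

\begin{remark}
Our competitors separate the faces of the cube. A film which is only locally minimizing might touch the whole frame and still have tunnels joining different faces; see \cite{BPP} for this question on the tetrahedron. Theorem \ref{thm:main} does not apply to such films, and we do not know whether one of them has smaller area than $\Sigma^*$.
\end{remark}

\end{document}
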